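\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\im}{Im}
\newcommand{\inp}[2]{\langle #1,#2\rangle}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}

\begin{document}
\title{Entire Grauert Tubes in Dimension Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Riemannian manifold has an entire Grauert tube if the complex structure adapted to its geodesics exists on the whole tangent bundle. Flat surfaces have this property, as does a two-parameter family of spheres of revolution found by Sz\H{o}ke. We prove that these, with the antipodal quotients of the spheres, are the only closed surfaces with entire tubes. No symmetry is assumed, and there is no hypothesis on the geodesic flow.
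\end{abstract}

\maketitle

\section{Introduction}

A real-analytic metric on a closed manifold $M$ determines a complex structure near the zero section of $TM$, characterised by the requirement that the tangent bundle of each geodesic be a holomorphic curve. These \emph{adapted complex structures} were introduced by Lempert \& Sz\H{o}ke \cite{LS} and by Guillemin \& Stenzel \cite{GS} in connection with the homogeneous complex Monge--Amp\`ere equation. When the structure exists on all of $TM$, one says that $M$ has an \emph{entire Grauert tube}. This forces the sectional curvature to be non-negative \cite{LS}, and it is a basic problem to decide which metrics occur.

Compact symmetric spaces and normal homogeneous spaces are examples \cite{Szoke,Szoke:hom}, and Aguilar \cite{Aguilar} obtained others by taking quotients. Classifications have needed extra hypotheses. Sz\H{o}ke \cite{Szoke} treated surfaces of revolution in 1991 and found a two-parameter family, which may be written in spherical coordinates as
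\begin{equation}\label{eq:family}
g_{a,b}=\frac{d\vartheta^2}{a}+\frac{\sin^2\vartheta\,d\varphi^2}{a+b\sin^2\vartheta},\qquad a>0,\quad b\geqslant0.
\end{equation}
Aslam, Burns \& Irvine \cite{ABI} studied left-invariant metrics on $SU(2)$. Burns \& Leung \cite{BL} assumed periodicity of the geodesic flow in place of symmetry, and showed that a Zoll sphere with an entire tube is round. To our knowledge the problem without such hypotheses has remained open even on $S^2$.

Here we solve it for all closed surfaces. We show that a metric on $S^2$ with an entire tube is isometric to one of the metrics \eqref{eq:family}; the other surfaces are then easily dealt with. In particular, the rotational symmetry that Sz\H{o}ke assumed is automatic.

The proof has two stages. The first identifies the tube of a two-sphere with the affine quadric $x_1^2+x_2^2+x_3^2=1$. This includes the two-dimensional case of Burns' conjecture that entire tubes are affine varieties (see \cite{Burns,BL}). Our use of $L^2$-estimates and dimension counts follows Demailly \cite{Demailly:affine} and Aguilar \& Burns \cite{AB}. The quadric is then recognised from its fundamental group at infinity, by the method of Mumford \cite{Mumford} and Ramanujam \cite{Ramanujam}. Algebraic complexifications of this kind are studied in general by Totaro \cite{Totaro}.

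At this point the inverse of the metric is a polynomial tensor on the quadric, of unknown degree. The second stage bounds the degree. Pulled back by the exponential map at a point, a polynomial becomes a function on $\R^2$ whose Fourier transform has compact support. The extent of this support in a given direction is a valuation, and the metric is bounded with respect to each of these valuations. As the conic at infinity has no real point, one of them must be the ordinary degree. This leaves only the quadratic forms in the angular momenta, which can be examined directly.

\section{Preliminaries}

\subsection{Adapted Complex Structures}

Let $(M,g)$ be a closed connected real-analytic Riemannian surface. Write $SM$ for the unit tangent bundle and $\mu$ for its Liouville measure. For $\xi\in SM$, let $\gamma_\xi$ be the geodesic with initial velocity $\xi$, and put
\[
\psi_\xi\colon\C\to TM,\qquad \psi_\xi(s+i\tau)=\tau\gamma_\xi'(s).
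\]
The tube of $M$ is \emph{entire} if $X=TM$ has a complex structure for which every $\psi_\xi$ is holomorphic. We need the following facts from \cite{LS,GS}.

The zero section $M$ is totally real, and $X$ is a complexification of it. The involution $\sigma(v)=-v$ is anti-holomorphic. The function $u(v)=|v|$ is plurisubharmonic and $u^2$ is strictly plurisubharmonic, so $X$ is Stein. Finally, the curvature of $g$ is non-negative.

For a holomorphic function $f$ on $X$ we put $f^*=\overline{f\circ\sigma}$ and $\|f\|=\sup_M|f|$. We identify the real and holomorphic tangent bundles of $X$. \emph{Until \S\ref{sec:main}, $M$ is a two-sphere with an entire tube.}

\subsection{Jacobi Fields}

Fix $\xi$, write $\psi=\psi_\xi$, and let $n$ be the unit normal along $\gamma_\xi$. A normal Jacobi field $yn$ comes from a variation of $\xi$ in $SM$. The corresponding variation of $\psi$ is a holomorphic section $Y$ of $\psi^*TX$, equal to $yn$ on the real axis. Let $Y_1$ and $Y_2$ be two such sections, normalised by $y_1y_2'-y_1'y_2=1$. The first part of the next lemma is from \cite{LS}.

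\begin{lemma}\label{lem:F}
We have $Y_2=FY_1$, where $F$ is meromorphic on $\C$ and maps the upper half-plane holomorphically into itself. On the real axis $F'=y_1^{-2}$. Moreover,
\begin{equation}\label{eq:Pick}
|F'(i\tau)|\leqslant\frac{\im F(i\tau)}{\tau}\qquad(\tau>0),
\end{equation}
and the right-hand side is bounded for $\tau\geqslant1$.
\end{lemma}

\begin{proof}
The sections are proportional on the real axis, with ratio $y_2/y_1$, and hence everywhere. The map $(\xi,\tau)\mapsto\psi_\xi(s+i\tau)$ is a diffeomorphism from $SM\times(0,\infty)$ to $X\setminus M$. So $\psi'$, $i\psi'$, $Y_1$ and $Y_2$ form a real basis when $\tau>0$, and likewise when $\tau<0$. Thus $F$ is finite and non-real off the real axis. As $F'=y_1^{-2}>0$ on that axis, $\im F>0$ above it. The Schwarz--Pick lemma gives \eqref{eq:Pick}, and also $\im F(i\tau)\leqslant\tau\im F(i)$ for $\tau\geqslant1$.
\end{proof}

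\subsection{Supports of Fourier Transforms}

Let $\cE$ be the algebra of Fourier transforms $G(p)=T(e^{-i\inp p\cdot})$ of compactly supported distributions $T$ on $\R^2$. By the Paley--Wiener--Schwartz theorem, these are the entire functions of exponential type on $\C^2$ that grow at most polynomially on $\R^2$. For $G\ne0$ and a unit vector $\theta\in\R^2$, put
\[
h_G(\theta)=\max\{\inp\theta k: k\in\operatorname{supp}T\},
\]
and set $h_0=-\infty$. The function $h_G$ is continuous, and
\begin{equation}\label{eq:PW}
|G(i\tau\theta)|\leqslant C(1+\tau)^Ne^{\tau h_G(\theta)}\qquad(\tau\geqslant0)
\end{equation}
for some $C$ and $N$. Differential operators with polynomial coefficients preserve $\cE$ and do not increase $h_G$. We also have
\begin{equation}\label{eq:supports}
h_{G_1+G_2}\leqslant\max(h_{G_1},h_{G_2}),\qquad h_{G_1G_2}=h_{G_1}+h_{G_2}.
\end{equation}
The equality is the Titchmarsh--Lions theorem on supports \cite[Theorem 4.3.3]{Hormander}.

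The following converse to \eqref{eq:PW} is a form of the support theorem for the Radon transform. The proof is that of Strichartz \cite{Strichartz}.

\begin{lemma}\label{lem:Radon}
Let $G\in\cE$ and let $h$ be a continuous function on the unit circle. If $\limsup_{\tau\to\infty}\tau^{-1}\log|G(i\tau\theta)|\leqslant h(\theta)$ for every $\theta$, then $h_G\leqslant h$.
\end{lemma}

\begin{proof}
The function $z\mapsto G(z\theta)$ is the Fourier transform of the image of $T$ under $k\mapsto\inp\theta k$. By the Phragm\'en--Lindel\"of and Paley--Wiener theorems in one variable, this image is supported in $(-\infty,h(\theta)]$.

Fix a unit vector $\theta_0$ and $c>h(\theta_0)$, and let $\chi$ be a smooth function vanishing on $(-\infty,c]$. Then $T(\chi(\inp\theta\cdot))=0$ for all $\theta\in\R^2$ near $\theta_0$. Differentiate in $\theta$. For each $m$, every such $\chi$ is the $m$th derivative of another, so we get $T(P\chi(\inp{\theta_0}\cdot))=0$ for all polynomials $P$. Hence $T$ vanishes where $\inp{\theta_0}\cdot>c$.
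\end{proof}

\section{The Complexified Geodesic Flow}

The metric itself may acquire poles on $X$, so we work with its inverse. For a section $\Gamma$ of $S^2TX$ we abbreviate $\Gamma(df,dh)$ to $\Gamma(f,h)$.

\begin{proposition}\label{prop:Gamma}
The tensor $g^{-1}$ extends to a holomorphic section $\Gamma$ of $S^2TX$. For a holomorphic function $f$ we have, along each $\psi$,
\begin{equation}\label{eq:Wronskian}
\Gamma(f,f)=(f')^2+(Y_1f)(Y_2f)'-(Y_1f)'(Y_2f),
\end{equation}
where primes denote $d/dz$. Off the real axis,
\begin{equation}\label{eq:Gamma}
\Gamma=\psi'\otimes\psi'+F'\,Y_1\otimes Y_1.
\end{equation}
\end{proposition}

\begin{proof}
Let $W(\xi,z)$ be the right-hand side of \eqref{eq:Wronskian}, formed using Jacobi fields with fixed initial conditions. It is smooth on $SM\times\C$ and entire in $z$. For real $z$ it equals $(f')^2+(nf)^2$, the value of $g^{-1}(df,df)$ at $\gamma_\xi(z)$.

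Define $w$ on $X\setminus M$ by $w(\tau\xi)=W(\xi,i\tau)$. The identity theorem shows that $w\circ\psi_\xi=W(\xi,\cdot)$ on the upper half-plane. It also shows that, near $M$, the function $w$ is the local holomorphic extension of $g^{-1}(df,df)$.

As $w$ is holomorphic along each $\psi$, the remaining Cauchy--Riemann equation is $dw(Y_2)=F\,dw(Y_1)$. The functions $dw(Y_j)$ are derivatives of $W$ in $\xi$, so both sides are holomorphic in $z$. They agree for small $\tau$ and therefore for all $\tau>0$. Thus $g^{-1}(df,df)$ extends holomorphically to $X$, and by polarisation so does $g^{-1}(df,dh)$.

If $df_1\wedge df_2\not\equiv0$, the extensions of the $g^{-1}(df_i,df_j)$ are the coefficients of a meromorphic extension of $g^{-1}$, holomorphic wherever $df_1\wedge df_2\ne0$. These extensions all agree. Since $X$ is Stein, global functions give coordinates at each point, so there are no poles. Equation \eqref{eq:Gamma} holds on the real axis where $y_1\ne0$, and follows by analytic continuation.
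\end{proof}

Let $\Xi$ be the Hamiltonian vector field of $\frac12\Gamma(p,p)$ on the holomorphic cotangent bundle $T^*X$. On $T^*M$ it generates the geodesic flow.

\begin{proposition}\label{prop:complete}
Every integral curve of $\Xi$ is defined for all complex time.
\end{proposition}

\begin{proof}
At each $z\in\C$, the vectors $Y_1$ and $Y_2$ span a complex line transverse to $\psi'$. So the conditions $p(\psi')=1$ and $p(Y_1)=p(Y_2)=0$ define a holomorphic lift of $\psi$ to $T^*X$. It is an integral curve of $\Xi$ on the real axis, and hence on $\C$. After rescaling, this proves the claim for all initial points in $T^*M$.

Embed the Stein manifold $T^*X$ as a closed submanifold of some $\C^N$, and let $w$ be a coordinate function. Along the integral curve through $q$, it has Taylor series $\sum c_m(q)t^m$ with $c_m=\Xi^mw/m!$. By local existence and Cauchy's estimates, the functions $U_m=m^{-1}\log|c_m|$ are locally uniformly bounded above. They are plurisubharmonic, and they tend to $-\infty$ pointwise on $T^*M$.

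Suppose they do not tend to $-\infty$ locally uniformly on $T^*X$. Then a subsequence converges in $L^1_{\mathrm{loc}}$ to a plurisubharmonic function $U\not\equiv-\infty$. Along this subsequence, $\limsup U_m=U$ outside a pluripolar set \cite{BT}. This makes $T^*M$ pluripolar, which is false for a totally real submanifold of maximal dimension.

So all the series are entire in $t$. By analytic continuation, the curves they define stay in $T^*X$ and are integral curves of $\Xi$.
\end{proof}

\section{Functions of Exponential Type}

For $d>0$, let $\cA_d$ be the set of holomorphic functions on $X$ with
\begin{equation}\label{eq:type}
|f|\leqslant\|f\|\,e^{d\cdot u}.
\end{equation}
An entire function of exponential type at most $d$ that is bounded by $m$ on $\R$ is bounded by $me^{d|\im z|}$ on $\C$ \cite[Theorem 6.2.4]{Boas}. So $f\in\cA_d$ if and only if $f\circ\psi_\xi$ has exponential type at most $d$ for a dense set of $\xi$. In particular $\cA_d$ is a vector space, and $\cA=\bigcup_d\cA_d$ is an algebra closed under $f\mapsto f^*$. Let $\cK$ be its field of fractions.

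\begin{lemma}\label{lem:exp}
Let $o\in M$ and identify $T_oM$ isometrically with $\R^2$. If $f\in\cA$, then $\tilde f=f\circ\exp_o$ lies in $\cE$. If $f,h\in\cA$, then $\Gamma(f,h)\in\cA$.
\end{lemma}

\begin{proof}
Let $f\in\cA_d$ and let $P_m$ be the homogeneous term of degree $m$ in the Taylor series of $\tilde f$. Cauchy's estimates along the curves $\psi$ through $o$ give $|P_m|\leqslant\|f\|(ed/m)^m$ on the real unit circle. There $P_m$ is a trigonometric polynomial of degree at most $m$, so the maximum principle gives
\[
|P_m(p)|\leqslant\|f\|\,(ed/m)^m\max_\pm|p_1\pm ip_2|^m\qquad(p\in\C^2).
\]
Thus $\tilde f$ extends to an entire function of exponential type at most $\sqrt2\,d$. It is bounded on $\R^2$, so it lies in $\cE$.

Put $R=p_1\partial_2-p_2\partial_1$. Along the geodesic from $o$ in the direction $\theta$, the Jacobi field with $y(0)=0$ and $y'(0)=1$ satisfies
\begin{equation}\label{eq:polar}
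(Yf)(z)=(R\tilde f)(z\theta).
\end{equation}
This has exponential type at most $\sqrt2\,d$. The point $o$ was arbitrary, and the normal Jacobi fields along a geodesic are spanned by those that vanish somewhere. So the same bound holds for all of them. Now \eqref{eq:Wronskian} shows that $\Gamma(f,f)\in\cA$, and we polarise.
\end{proof}

To produce elements of $\cA$ we use two-forms, for which the $L^2$-theory needs no curvature bound. Let $\cB$ be the $\cA$-module of holomorphic two-forms $\alpha$ with $\int_Xe^{-ku}\alpha\wedge\bar\alpha<\infty$ for some $k$. The determinant of $\Gamma$ gives a holomorphic symmetric pairing on two-forms, with
\[
\inp{df\wedge dh}{df\wedge dh}=\Gamma(f,f)\Gamma(h,h)-\Gamma(f,h)^2.
\]
It is non-degenerate along $M$.

\begin{lemma}\label{lem:forms}
The one-jets of an element of $\cB$ may be prescribed at any finite set of points. If $\alpha,\beta\in\cB$, then $\inp\alpha\beta\in\cA$.
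\end{lemma}

\begin{proof}
The function $\rho=\sqrt{1+u^2}$ is strictly plurisubharmonic, since $dd^cu\geqslant0$ gives $dd^c\rho\geqslant\frac12\rho^{-3}dd^c(u^2)$. We use the following form of H\"ormander's theorem \cite{Demailly:L2}. If $\phi$ is a weight on a Stein surface with $i\partial\bar\partial\phi\geqslant\omega$ for a K\"ahler form $\omega$, then each $\bar\partial$-closed $(2,1)$-form in $L^2(e^{-\phi},\omega)$ is $\bar\partial$ of a $(2,0)$-form in $L^2(e^{-\phi})$.

Take $\phi=k\rho+3\sum_j\chi_j\log|\zeta_j|^2$, where $\zeta_j$ are coordinates centred at the given points, $\chi_j$ are cut-off functions and $k$ is large. Choose a smooth compactly supported $(2,0)$-form that is holomorphic near these points and has the required jets. The theorem corrects it to an element of $\cB$, and the weight makes the correction vanish to order two at each point.

For the second claim it is enough to treat $f=\inp\alpha\alpha$. Take the Jacobi fields with initial data $(1,0)$ and $(0,1)$. At the point $\tau\xi$, equation \eqref{eq:Gamma} and the relation $Y_2=FY_1$ give
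\[
f=F'\,\alpha(\psi',Y_1)^2,\qquad
\alpha\wedge\bar\alpha=4\,|\alpha(\psi',Y_1)|^2\im F\;d\mu\,d\tau.
\]
By \eqref{eq:Pick}, $\int|f|\,\tau e^{-k\tau}\,d\mu\,d\tau<\infty$ for some $k>0$. Now $f$ is bounded where $\tau\leqslant1$, and $\mu$ is invariant under the geodesic flow and under $\xi\mapsto-\xi$. Hence
\[
\int_{SM}\int_\C|f(\psi_\xi(z))|\,e^{-(k+1)|z|}\,ds\,d\tau\,d\mu(\xi)<\infty.
\]
For almost every $\xi$ the inner integral is finite, and then $f\circ\psi_\xi$ has exponential type at most $k+1$ by the mean value inequality. So $f\in\cA_{k+1}$.
\end{proof}

\begin{proposition}\label{prop:field}
The field $\cK$ is finitely generated over $\C$, of transcendence degree two. Any two points of $X$ are separated by an element of $\cK$ holomorphic at both. Elements of $\cA$ have arbitrary one-jets at any point of $M$.
\end{proposition}

\begin{proof}
The last two claims follow from Lemma \ref{lem:forms}, since $\alpha/\beta=\inp\alpha\beta/\inp\beta\beta$ lies in $\cK$.

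Suppose $f\in\cA_d$ has $\|f\|=1$ and vanishes to order $m$ at $o\in M$. Let $D$ be the diameter of $M$. Some geodesic from $o$ reaches a point with $|f|=1$ within time $D$. The Schwarz lemma on the disc $|z|\leqslant eD$ and \eqref{eq:type} give $1\leqslant e^{-m}e^{eDd}$, so $m\leqslant eDd$. Hence $\dim\cA_d\leqslant C(1+d)^2$.

Choose algebraically independent $f_1,f_2\in\cA_c$. Suppose $h_1,\dots,h_r\in\cA_{c'}$ are linearly independent over $\C(f_1,f_2)$. The products $f_1^if_2^jh_l$ with $i+j\leqslant k$ are then independent elements of $\cA_{ck+c'}$. Letting $k\to\infty$ gives $r\leqslant2Cc^2$. So the $\C(f_1,f_2)$-span of $\cA$ is a finite-dimensional integral domain. It is therefore a field, and equals $\cK$.
\end{proof}

\section{The Tube as an Algebraic Surface}

We first compactify $X$, and then use the real structure to identify the curve at infinity.

\begin{proposition}\label{prop:compact}
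There is a smooth projective surface $S$ with function field $\cK$, and a curve $B\subset S$ with simple normal crossings, such that $X=S\setminus B$. The involution $\sigma$ extends anti-holomorphically to $S$.
\end{proposition}

\begin{proof}
\emph{Step 1: a dense open subset is affine.} Fix a non-zero $\alpha_0\in\cB$. Choose generators $f_1,\dots,f_N\in\cA$ of $\cK$, with $df_1\wedge df_2\not\equiv0$. We include among them $\inp{\alpha_0}{\alpha_0}$ and
\[
J=\Gamma(f_1,f_1)\Gamma(f_2,f_2)-\Gamma(f_1,f_2)^2,
\]
both of which are non-zero elements of $\cA$. The map $\mathbf f=(f_1,\dots,f_N)$ sends $X$ to an irreducible affine surface $W$ with function field $\cK$.

Choose a non-zero polynomial $q$ on $W$, divisible by $J$ and $\inp{\alpha_0}{\alpha_0}$, with the following properties. The set $W^\circ=\{q\ne0\}$ is smooth, $f_1$ and $f_2$ are local coordinates on it, and the rational functions $\Gamma(f_i,f_j)$ are regular there. These functions then define a holomorphic Riemannian metric on $W^\circ$. On $X^\circ=\mathbf f^{-1}(W^\circ)$ we have $J\ne0$, so $\mathbf f\colon X^\circ\to W^\circ$ is a local biholomorphism preserving the metrics. It is injective, because rational functions of $\mathbf f$ separate points.

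Let $y\in W^\circ$ lie in the closure of the image. A nearby point $\mathbf f(x)$ is joined to $y$ by a geodesic $c\colon[0,1]\to W^\circ$ of the holomorphic metric. Lift its initial covector to $T_x^*X$. By Proposition \ref{prop:complete}, the integral curve of $\Xi$ through this covector exists on $[0,1]$; let $\hat c$ be its projection to $X$. The real-analytic curves $\mathbf f\circ\hat c$ and $c$ agree near $0$, so $y=\mathbf f(\hat c(1))$. As $W^\circ$ is connected, $\mathbf f$ identifies $X^\circ$ with $W^\circ$.

\emph{Step 2: an open embedding.} Consider the curve $Z=X\setminus X^\circ$. The group $H_2(X,X^\circ)\cong H^2_c(Z)$ is free on the irreducible components of $Z$. In the exact sequence
\[
H_2(X)\to H_2(X,X^\circ)\to H_1(X^\circ)
\]
the outer groups are finitely generated, so $Z$ has finitely many components.

Choose $\alpha\in\cB$ vanishing identically on none of them. Its zero set in $X^\circ$ is the algebraic curve $\{\alpha/\alpha_0=0\}$, which has finitely many ends. Distinct zeros of $\alpha$ on $Z$ give distinct ends, so there are finitely many such zeros.

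By Lemma \ref{lem:forms} there is thus a finite-dimensional space $V\subset\cB$ that has no common zero, contains $\alpha_0$ and the $f_i\alpha_0$, and realises all one-jets at some point of each component of $Z$. We may take $V$ invariant under $\beta\mapsto\overline{\sigma^*\beta}$. The Zariski closure of the image of $X\to\mathbb P(V^*)$ is a surface with function field $\cK$. Let $S$ be its normalisation and $\Phi\colon X\to S$ the induced equivariant map.

The map $\Phi$ determines $\mathbf f$ where $\alpha_0\ne0$. So each fibre of $\Phi$ is either one point of $X^\circ$ or an analytic subset of $Z$ containing no component. The fibres are therefore discrete, and $\Phi$ is open. An open map that is injective on a dense open set is injective. As $S$ is normal, $\Phi$ is an open embedding. We resolve the singularities of $S$ equivariantly; they lie outside $X$.

\emph{Step 3: the complement.} On $W^\circ$ the map $\Phi$ is a dominant algebraic morphism. So $B=S\setminus X$ is contained in an algebraic curve $C$. Let $B'$ be the union of those components of $C$ that lie in $B$.

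Let $f$ be holomorphic on $X$. Along each other component of $C$, away from the singular points of $C$, the polar part of the Laurent expansion of $f$ vanishes on a non-empty open set, and hence identically. Together with Hartogs' theorem, this shows that $f$ extends to $S\setminus B'$. As $X$ is holomorphically convex, $B=B'$. Further equivariant blow-ups give $B$ simple normal crossings.
\end{proof}

\begin{theorem}\label{thm:quadric}
In Proposition \ref{prop:compact} one may take $S$ to be a smooth quadric in $\mathbb P^3$ and $B$ a conic $E$ without real points. In suitable real coordinates, $X$ is
\[
Q=\{x\in\C^3:x_1^2+x_2^2+x_3^2=1\}
\]
and $M=Q\cap\R^3$.
\end{theorem}

\begin{proof}
The fixed set of $\sigma$ in $S$ is a totally real surface, so it has no open subset contained in $B$. Its intersection with $X$ is the compact set $M$. Hence $\sigma$ has no fixed point on $B$.

Let $N$ be the boundary of a regular neighbourhood of $B$. The single end of $X=TS^2$ is collared both by $N$ and by $\R\mathbb P^3$, so $B$ is connected and $\pi_1(N)=\Z/2$. The standard computation of $H_1(N)$ (cf.\ \cite{Mumford}) shows that $B$ is a tree of rational curves whose intersection matrix has determinant $\pm2$.

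The involution fixes no edge of the dual tree, as this would give a fixed point on $B$. It therefore preserves exactly one component $E$, and the branches of $B$ at $E$ occur in disjoint pairs $T$, $\sigma T$. We will show that all the branches can be blown down.

Each branch $T$ is negative definite. Indeed, if a divisor $D$ on $T$ had $D^2>0$, then $D$ and $\sigma D$ would contradict the Hodge index theorem. If $D\ne0$ were in the kernel of the form on $T$, then $D-\sigma D$ would be in the kernel of the form on $B$.

So $T$ contracts to a normal point, through which the image of $E$ passes with one branch. Let $N_T$ be the exterior of this branch in the link of the point. The manifold $N$ is obtained from a circle bundle over $E$, minus one disc for each branch, by attaching the $N_T$ along tori. Killing the class of the circle fibre in $\pi_1(N_T)$ gives the fundamental group of the link, whose abelianisation has order $d_T=|\det T|$.

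Suppose the boundary of $N_T$ is compressible. By the loop theorem \cite{Hempel}, $N_T$ is the connected sum of a solid torus and a closed manifold. This summand occurs twice in $N$, once for $T$ and once for $\sigma T$. As $\pi_1(N)$ is finite, it is simply connected, and we may discard it in computing fundamental groups. Then $\pi_1(N_T)=\Z$, and the circle fibration extends over the solid torus with a fibre of multiplicity $d_T$.

If in addition $d_T=1$, the link is simply connected, so the point is smooth by Mumford's theorem \cite{Mumford}. The image of $E$ is then a plane branch with knot group $\Z$. Its Milnor number is the degree of its Alexander polynomial \cite{Milnor}, so is zero, and the branch is smooth. In this case we blow down $T$ and $\sigma T$, keeping all the properties of $(S,B)$. We may thus assume that $d_T\geqslant2$ whenever $\partial N_T$ is compressible.

Let $N'$ be the Seifert manifold formed by the circle bundle and the solid tori. If $N'$ has boundary, then it has at least two boundary tori, so its boundary is incompressible \cite{Scott}. These tori are then incompressible on both sides, giving $\Z^2\subset\pi_1(N)$, which is impossible. So $N'$ is closed, with one exceptional fibre for each branch. If there were four or more, $\pi_1(N)$ would map onto an infinite orbifold group \cite{Scott}.

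Suppose there are exactly two branches. Put $t=\det T$, and let $t'$ be the determinant of $T$ with the component meeting $E$ removed. Then
\[
\pm2=\det B=t\,(t\,E^2-2t').
\]
As $|t|\geqslant2$, we get $|t|=2$, and then the right-hand side is divisible by $4$. This contradiction shows that $B=E$ and $E^2=\pm2$.

A non-constant element of $\cA$ has poles only on $E$, so $E^2\geqslant0$ and hence $E^2=2$. As $X$ is simply connected, $H^1(S,\mathcal O)=0$. The sequence
\[
0\to\mathcal O\to\mathcal O(E)\to\mathcal O_{\mathbb P^1}(2)\to0
\]
now shows that $|E|$ has no base points and maps $S$ birationally onto an irreducible quadric in $\mathbb P^3$. No curve is contracted, since $X$ is Stein. So the map is an isomorphism. Choosing a real basis $1,x_1,x_2,x_3$ of $H^0(\mathcal O(E))$ presents $X$ as a real affine quadric. Its real locus is the compact surface $M$, so it is an ellipsoid.
\end{proof}

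\section{Surfaces with Entire Tubes}\label{sec:main}

Theorem \ref{thm:quadric} determines the complex manifold $X$. It remains to find the metrics that give rise to it.

\begin{theorem}\label{thm:main}
A closed connected real-analytic Riemannian surface has an entire Grauert tube if and only if it is isometric to one of the following:
\begin{enumerate}
\item[(i)] a flat torus or a flat Klein bottle;
\item[(ii)] the sphere with one of the metrics $g_{a,b}$ of \eqref{eq:family}, where $a>0$ and $b\geqslant0$;
\item[(iii)] the quotient of a sphere in \textup{(ii)} by the antipodal map.
\end{enumerate}
\end{theorem}

The first two parts of the proof show that a two-sphere with an entire tube is as in (ii). In them we identify $X$ with $Q$ by Theorem \ref{thm:quadric}. The third part deals with the other surfaces and with existence.

\subsection{The Degree of the Metric}

Fix $o\in M$. For a unit vector $\theta\in T_oM$ and a non-zero $f\in\cA$, Lemma \ref{lem:exp} allows us to define
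\[
v_\theta(f)=h_{\tilde f}(\theta).
\]
By \eqref{eq:supports}, $-v_\theta$ extends to a real valuation of $\cK$ that is trivial on $\C$. For each non-zero $f\in\cK$ the function $\theta\mapsto v_\theta(f)$ is continuous. Complex conjugation on $\R^2$ reflects the support of the Fourier transform, so
\begin{equation}\label{eq:conj}
v_{-\theta}(f^*)=v_\theta(f).
\end{equation}

\begin{lemma}\label{lem:bounded}
For every $\theta$ and all non-zero $f,h\in\cK$,
\[
v_\theta(\Gamma(f,h))\leqslant v_\theta(f)+v_\theta(h).
\]
\end{lemma}

\begin{proof}
First let $f,h\in\cA$. Apply \eqref{eq:Gamma} along the geodesic from $o$ in the direction $\theta$, taking for $Y_1$ the field in \eqref{eq:polar}. At the point $i\tau\theta$ this gives
\[
\widetilde{\Gamma(f,h)}=(D_\theta\tilde f)(D_\theta\tilde h)+F'(i\tau)\,(R\tilde f)(R\tilde h),
\]
where $D_\theta$ is the directional derivative. By Lemma \ref{lem:F}, $F'(i\tau)$ is bounded as $\tau\to\infty$. So \eqref{eq:PW} shows that the left-hand side grows with exponent at most $v_\theta(f)+v_\theta(h)$. This holds for every $\theta$, and $\widetilde{\Gamma(f,h)}\in\cE$ by Lemma \ref{lem:exp}. The inequality now follows from Lemma \ref{lem:Radon}.

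It extends to fractions, because $\Gamma(f,h)/(fh)$ is bilinear in $df/f$ and $dh/h$.
\end{proof}

\begin{proposition}\label{prop:degree}
For some $\theta$, the function $v_\theta$ is a positive multiple of the order of pole along $E$. Consequently each $\Gamma(x_i,x_j)$ is a polynomial of degree at most two on $Q$.
\end{proposition}

\begin{proof}
Given $\theta$, Proposition \ref{prop:field} provides $f=f^*$ in $\cA$ that is not constant along the geodesic from $o$ in the direction $\theta$. The Fourier transform of the real function $\tilde f$ has symmetric support. If $v_\theta(f)\leqslant0$, this support lies in $\theta^\perp$, and $z\mapsto\tilde f(z\theta)$ is a polynomial. Being bounded on $\R$, it would be constant. So $v_\theta(f)>0$.

As $f$ is regular on $Q$, the centre of the valuation $-v_\theta$ on $S$ does not meet $Q$. It is therefore either the curve $E$ or a point of $E$.

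Suppose that for every $\theta$ it is a point $c(\theta)$. Given $c\in E$, choose an affine neighbourhood of $c$, with coordinate ring generated by non-zero functions $r_1,\dots,r_k$ vanishing at $c$. Then $c(\theta)=c$ if and only if $v_\theta(r_j)<0$ for all $j$. This is an open condition on $\theta$. So $c(\theta)$ is locally constant on the circle, and hence constant. But \eqref{eq:conj} gives $c(-\theta)=\sigma c(\theta)$, and $\sigma$ has no fixed point on $E$.

So for some $\theta$ the centre is $E$. The local ring of $E$ is a discrete valuation ring, which gives the first claim. By Lemma \ref{lem:bounded}, the regular function $\Gamma(x_i,x_j)$ on $Q$ has a pole of order at most two along $E$. Such functions are the restrictions of polynomials of degree at most two.
\end{proof}

\subsection{Quadratic Metrics}

Let $G$ be the symmetric matrix with entries $\Gamma(x_i,x_j)$. As $\sum x_j^2$ is constant, $Gx=0$ on $Q$. Using the equation of $Q$, write $G=G_1+G_2$ with $G_k$ homogeneous of degree $k$. By parity and homogeneity, $G_1x$ and $G_2x$ both vanish on $\C^3$.

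The coefficients of $G_1$ form a three-tensor that is symmetric in its first two indices and skew in its last two, so $G_1=0$. The polynomial $p^{t}G_2(x)p$ has bidegree $(2,2)$ and is unchanged by $p\mapsto p+sx$. It is thus a highest weight vector of weight zero for the action of $SL(2,\C)$ on pairs $(x,p)$, and so is invariant. By the first fundamental theorem for $SL(2,\C)$, it is a quadratic form in the angular momentum $L=x\times p$.

This form is real and positive definite, as $g$ is Riemannian. After a rotation,
\[
\Gamma(p,p)=a_1L_1^2+a_2L_2^2+a_3L_3^2,\qquad a_j>0.
\]
Up to the direction of time, along integral curves of $\Xi$ we have Euler's equations
\[
\dot L_1=\kappa_1L_2L_3,\qquad \dot L_2=\kappa_2L_3L_1,\qquad \dot L_3=\kappa_3L_1L_2,
\]
where $\kappa_1=a_2-a_3$, and so on cyclically.

Suppose the $a_j$ are distinct. Choose square roots $\rho_j$ of $\kappa_j$ and put $c_j=\rho_j/(\rho_1\rho_2\rho_3)$. Then $L(t)=c/(1-t)$ is a solution. The plane $c^\perp\subset\C^3$ is not totally isotropic, so it contains a point $x$ of $Q$. The covector $p=c\times x$ at $x$ has $x\times p=c$. The integral curve through it cannot be continued to $t=1$, contradicting Proposition \ref{prop:complete}.

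So two of the $a_j$ are equal, and we may write
\begin{equation}\label{eq:cometric}
\Gamma(p,p)=a\,(L_1^2+L_2^2+L_3^2)+b\,L_3^2,\qquad a>0,\quad a+b>0.
\end{equation}
This is the inverse of the metric given by the formula in \eqref{eq:family}.

To find the sign of $b$, rescale so that $a=1$. Along a meridian, $\vartheta$ is arc length, and the Killing field $\partial_\varphi$ is a normal Jacobi field with $y_1^{-2}=\sin^{-2}\vartheta+b$. Hence $F(z)=bz-\cot z$, up to a real constant, and
\[
\im F(i\tau)=b\tau+\coth\tau.
\]
By Lemma \ref{lem:F} this is positive for all $\tau>0$. So $b\geqslant0$, and $(M,g)$ is as in (ii).

\subsection{Other Surfaces and Existence}

Let $M$ be any closed connected surface with an entire tube. Its curvature is non-negative. If $\chi(M)\leqslant0$, then $M$ is flat by the Gauss--Bonnet theorem. Otherwise its universal cover is a sphere, which also has an entire tube and so carries a metric $g_{a,b}$.

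The isometries of $g_{a,b}$ lie in $O(3)$. For $b=0$ this is clear. For $b>0$, the curvature is $a+3b$ at the poles and $a^2/(a+b)$ on the equator, so the identity component of the isometry group is the circle of rotations. Every isometry therefore permutes the poles, and is determined by its derivative at one of them; so it lies in $O(2)\times O(1)$. The only free involution of $S^2$ in $O(3)$ is the antipodal map. This gives (iii).

Conversely, the tube of a flat surface is a quotient of $\C^2$. The metrics in (ii) have entire tubes by \cite{Szoke}. They are also covered by the quotient construction of \cite{Aguilar}: for $b>0$, equation \eqref{eq:cometric} describes the Riemannian quotient of the product of a round sphere and a circle by the diagonal circle action. Finally, isometries act holomorphically on the tube \cite{LS}, so the complex structure descends to the surfaces in (iii). This completes the proof of Theorem \ref{thm:main}. \qed

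\begin{remark}
By \eqref{eq:cometric}, the geodesic flow of $g_{a,b}$ is a round geodesic flow composed with a rotation at the rate $bL_3$. It is periodic only when $b=0$. So Theorem \ref{thm:main} contains the two-dimensional case of the theorem of Burns \& Leung \cite{BL}. It also shows that, up to scale, the metrics on $S^2$ with entire tubes form a half-line with the round metric as its end point.
\end{remark}

\begin{remark}
The restriction to surfaces is essential to two of our arguments. Theorem \ref{thm:quadric} rests on the topology of plumbed three-manifolds. Proposition \ref{prop:degree} uses the fact that a proper irreducible subvariety of $E$ is a point. We do not obtain a classification in higher dimensions.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Aguilar} R.~M. Aguilar, \emph{Symplectic reduction and the homogeneous complex Monge--Amp\`ere equation}, Ann. Global Anal. Geom. \textbf{19} (2001), 327--353.

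\bibitem{AB} R.~M. Aguilar and D.~Burns, \emph{On the algebraicization of certain Stein manifolds}, preprint.

\bibitem{ABI} V.~Aslam, D.~Burns and D.~Irvine, \emph{Left-invariant Grauert tubes on $SU(2)$}, Q. J. Math. \textbf{69} (2018), 871--885.

\bibitem{BT} E.~Bedford and B.~A. Taylor, \emph{A new capacity for plurisubharmonic functions}, Acta Math. \textbf{149} (1982), 1--40.

\bibitem{Boas} R.~P. Boas, \emph{Entire functions}, Academic Press, New York, 1954.

\bibitem{Burns} D.~Burns, \emph{Curvatures of Monge--Amp\`ere foliations and parabolic manifolds}, Ann. of Math. \textbf{115} (1982), 349--373.

\bibitem{BL} D.~Burns and K.~K. Leung, \emph{The complex Monge--Amp\`ere equation, Zoll metrics and algebraization}, Math. Ann. \textbf{371} (2018), 1--40.

\bibitem{Demailly:L2} J.-P. Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup. \textbf{15} (1982), 457--511.

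\bibitem{Demailly:affine} J.-P. Demailly, \emph{Mesures de Monge--Amp\`ere et caract\'erisation g\'eom\'etrique des vari\'et\'es alg\'ebriques affines}, M\'em. Soc. Math. France \textbf{19} (1985).

\bibitem{GS} V.~Guillemin and M.~Stenzel, \emph{Grauert tubes and the homogeneous Monge--Amp\`ere equation}, J. Differential Geom. \textbf{34} (1991), 561--570.

\bibitem{Hempel} J.~Hempel, \emph{3-manifolds}, Ann. of Math. Studies, vol.~86, Princeton University Press, 1976.

\bibitem{Hormander} L.~H\"ormander, \emph{The analysis of linear partial differential operators I}, Springer, Berlin, 1983.

\bibitem{LS} L.~Lempert and R.~Sz\H{o}ke, \emph{Global solutions of the homogeneous complex Monge--Amp\`ere equation and complex structures on the tangent bundle of Riemannian manifolds}, Math. Ann. \textbf{290} (1991), 689--712.

\bibitem{Milnor} J.~Milnor, \emph{Singular points of complex hypersurfaces}, Ann. of Math. Studies, vol.~61, Princeton University Press, 1968.

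\bibitem{Mumford} D.~Mumford, \emph{The topology of normal singularities of an algebraic surface and a criterion for simplicity}, Publ. Math. IH\'ES \textbf{9} (1961), 5--22.

\bibitem{Ramanujam} C.~P. Ramanujam, \emph{A topological characterisation of the affine plane as an algebraic variety}, Ann. of Math. \textbf{94} (1971), 69--88.

\bibitem{Scott} P.~Scott, \emph{The geometries of 3-manifolds}, Bull. London Math. Soc. \textbf{15} (1983), 401--487.

\bibitem{Strichartz} R.~S. Strichartz, \emph{Radon inversion---variations on a theme}, Amer. Math. Monthly \textbf{89} (1982), 377--384, 420--423.

\bibitem{Szoke} R.~Sz\H{o}ke, \emph{Complex structures on tangent bundles of Riemannian manifolds}, Math. Ann. \textbf{291} (1991), 409--428.

\bibitem{Szoke:hom} R.~Sz\H{o}ke, \emph{Adapted complex structures and Riemannian homogeneous spaces}, Ann. Polon. Math. \textbf{70} (1998), 215--220.

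\bibitem{Totaro} B.~Totaro, \emph{Complexifications of nonnegatively curved manifolds}, J. Eur. Math. Soc. \textbf{5} (2003), 69--94.

\end{thebibliography}

\end{document}
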